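\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{mathpazo,parskip,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cro}{\textup{\textsc{cr}}}
\newcommand{\pcr}{\textup{\textsc{pcr}}}
\newcommand{\ocr}{\textup{\textsc{ocr}}}
\newcommand{\acr}{\textup{\textsc{acr}}}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\hex}{\operatorname{hex}}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathbb F}

\title{The odd-crossing number of random graphs and expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every graph with $m$ edges has a drawing with at most $m^2/16$ crossings. We prove that this is asymptotically optimal for random graphs of average degree $e^{\omega(\sqrt{\log n})}$, even if we count only the pairs of independent edges that cross an odd number of times. The same holds for all regular graphs with normalized second eigenvalue $\lambda=e^{-\omega(\sqrt{\log n})}$, and this threshold is sharp. For larger $\lambda\le 1/2$, the smallest possible odd-crossing number has order $m^2\min\{1,\log^2(1/\lambda)/\log n\}$. The algebraic crossing number of an expander, in contrast, always has order $m^2$, so it can exceed the odd-crossing number by a factor of order $\log n$.
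\end{abstract}

\section{Introduction}

We consider finite simple graphs, and write $n$ and $m$ for the numbers of vertices and edges. In a \emph{drawing}, the vertices are points of the plane and the edges are simple arcs that avoid the other vertices and meet in finitely many proper crossings. Two edges are \emph{independent} if they have no common endpoint. They form an \emph{odd pair} if they cross an odd number of times.

Minimizing the number of crossings, of crossing pairs, or of odd pairs over the drawings of $G$ gives the \emph{crossing number} $\cro(G)$, the \emph{pair-crossing number} $\pcr(G)$ and the \emph{odd-crossing number} $\ocr(G)$ \cite{PT00a}. The different ways of treating adjacent edges lead to nine versions \cite{PT00b,KT23}; see Table 1 of \cite{AT26a}. The largest is $\cro(G)$. The smallest is $\ocr_-(G)$, the minimum number of independent odd pairs. The basic question about these parameters is how much can be saved by counting crossings modulo two.

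By the Crossing Lemma \cite{ACNS82,L83}, all nine are at least $cm^3/n^2$ when $m/n$ is large. Alm\'asi and T\'oth \cite{AT26a} obtained $c=1/41.4$ for drawings in which adjacent edges cross evenly, and then $c=1/35$ for $\ocr_-$ \cite{AT26b}. Hungerl\"ander \cite{H26} obtained every $c<2/27$ in the first setting, and reports that Nie extended his method to $\ocr_-$. For complete graphs nothing can be saved. Schaefer and \v{S}tefankovi\v{c} showed this by extending OpenAI's proof of the Harary--Hill conjecture.

\begin{theorem}[\cite{O26,SS26}]\label{thm:hill}
$\ocr_-(K_n)=\cro(K_n)=\frac14\lfloor\frac n2\rfloor\lfloor\frac{n-1}2\rfloor\lfloor\frac{n-2}2\rfloor\lfloor\frac{n-3}2\rfloor$.
\end{theorem}

If we place a graph $G$ at random in an optimal drawing of $K_n$, then two edges cross with probability at most $1/8$. Therefore
\begin{equation}\label{eq:upper}
\cro(G)\le m^2/16 .
\end{equation}
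For a typical sparse graph, the Crossing Lemma is far below this bound. Pach and T\'oth \cite{PT00b} proved that the crossing number of the random graph $G(n,p)$ has order $m^2$ once $np$ is large, and raised the question for the other versions. Spencer and T\'oth \cite{ST02} obtained the order $m^2$ for $\pcr$ when $p\ge n^{\varepsilon-1}$. For dense quasirandom graphs, the constant can be found by the regularity method, in the case of $\cro$ \cite{SP24} and of straight-line drawings \cite{FPS19}.

The usual tool for sparse graphs is the inequality $b(G)^2=O(\cro(G)+\sum_v d(v)^2)$, where $b(G)$ is the bisection width \cite{L83,PSS96}. For $\ocr$ it is known with an extra factor $\log^2n$ \cite{KM04,PT05}. Arguments of this kind do not give the right constant even for $\cro$.

We determine the odd-crossing number of random graphs asymptotically, down to average degrees far below every power of $n$.

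\begin{theorem}\label{thm:random}
Suppose that $\log(np)/\sqrt{\log n}\to\infty$. Then with high probability each of the nine crossing numbers of $G(n,p)$ equals $(\frac1{16}+o(1))m^2$.

More generally, let $F$ be any graph on $n$ vertices, and let $F_p$ be obtained by keeping each edge independently with probability $p$. Then with high probability
$$\ocr_-(F_p)=p^2\,\ocr_-(F)+o(p^2n^4).$$
\end{theorem}

The proof uses only eigenvalues. Let $M_G$ be the adjacency matrix of $G$, let $U$ be the $n\times n$ matrix with all entries $1/n$, and let $\|\cdot\|$ be the operator norm. A graph of average degree $d>0$ is a \emph{$\lambda$-expander} if its degrees are at most $2d$ and $\|M_G/d-U\|\le\lambda$. For a regular graph this says that all nontrivial eigenvalues have absolute value at most $\lambda d$.

\begin{theorem}\label{thm:exp}
For every $\varepsilon>0$ there is a $C$ such that, if $n\ge C$ and $\lambda\le e^{-C\sqrt{\log n}}$, then every $\lambda$-expander $G$ on $n$ vertices satisfies
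$$\Big(\frac1{16}-\varepsilon\Big)m^2\le\ocr_-(G)\le\cro(G)\le\frac{m^2}{16}.$$
\end{theorem}

The next theorem shows that the condition on $\lambda$ cannot be weakened, apart from the value of $C$.

\begin{theorem}\label{thm:sharp}
There are constants $c,C>0$ with the following properties.

(i) If $n\ge C$ and $0<\lambda\le1/2$, then every regular $\lambda$-expander on $n$ vertices satisfies
$$\ocr_-(G)\ge c\,\min\Big\{1,\frac{\log^2(1/\lambda)}{\log n}\Big\}\,m^2.$$

(ii) For every integer $q\ge C$ and every $\lambda$ with $e^{-q}\le\lambda\le1/2$, there is a regular $\lambda$-expander of degree at most $\lambda^{-C}$ with $q\le\log n\le Cq$ and
$$\ocr(G)\le C\,\frac{\log^2(1/\lambda)}{\log n}\,m^2.$$
\end{theorem}

In particular, taking $\lambda=1/2$, the bisection width inequality fails for $\ocr$ by a factor of order $\log n$.

This saving disappears if crossings are counted with signs, as proposed by Tutte \cite{Tu70}. The \emph{algebraic crossing number} $\acr(G)$ is the minimum, over all drawings, of $\sum_{\{e,f\}}|I(e,f)|$, where $I(e,f)$ is the sum of the signs of the crossings of $e$ and $f$. We have $\ocr\le\acr\le\cro$, and the examples in \cite{PSS08,T08} separate these parameters by constant factors.

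\begin{theorem}\label{thm:acr}
There is a $c>0$ such that every regular $\frac12$-expander with $n\ge1/c$ vertices has $\acr(G)\ge cm^2$. Consequently, there are arbitrarily large graphs of bounded degree with $\acr(G)=\Omega(\ocr(G)\log n)$.
\end{theorem}

To prove Theorems \ref{thm:random} and \ref{thm:exp}, we turn a drawing of a sparse graph into a drawing of a dense graph with about the same proportion of odd pairs. The dense drawing comes from the minimax theorem, as in the proofs of the dense model theorem in \cite{G10,RTTV08}. The difficulty is that every edge chooses its own side of every vertex. A drawing thus depends on about $mn$ bits, too many for a union bound. We handle these choices by approximating the value of a sparse maximum cut problem with a polynomial of degree $O(\sqrt{\log n})$.

This transfer is carried out in Section \ref{sec:frac} and applied in Section \ref{sec:lower}. Section \ref{sec:constr} contains the construction, and Section \ref{sec:acr} deals with the algebraic crossing number.

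\section{On fractional drawings}\label{sec:frac}

Let $V=\{1,\dots,n\}$. Put $\sigma(a,u)=-1$ if $a<u$, and $\sigma(a,u)=1$ otherwise. A \emph{marked pair} is a triple $(a,b,s)$ with $a,b\in V$ and $s\in\{\pm1\}^V$. Define
$$\kappa\big((a,b,s),(u,v,s')\big)=\sigma(a,u)\sigma(a,v)\sigma(b,u)\sigma(b,v)\cdot s(u)s(v)\cdot s'(a)s'(b).$$
If $\{a,b\}\cap\{u,v\}=\emptyset$, then exchanging the two arguments does not change $\kappa$. We use the standard description of crossing parities.

\begin{lemma}[\cite{Tu70,PT00a}]\label{lem:signs}
Let $G$ be a graph on $V$, and let $\mathcal O$ be a set of pairs of independent edges. Then $\mathcal O$ is the set of independent odd pairs of some drawing if and only if there are vectors $s_e\in\{\pm1\}^V$, $e\in E(G)$, such that $\mathcal O$ consists of the independent pairs $\{ab,uv\}$ with $\kappa((a,b,s_{ab}),(u,v,s_{uv}))=-1$.
\end{lemma}

The factors $\sigma$ describe the drawing in convex position, and $s_e(u)=-1$ means that the edge $e$ has been pulled over the vertex $u$.

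Let $A$ be a symmetric nonnegative $n\times n$ matrix with row sums at most $2$. A \emph{fractional drawing} of $A$ is a nonnegative measure $\mu$ on the marked pairs with $\sum_s\mu(a,b,s)=A_{ab}/n$ for all $a,b$. Its total mass $|\mu|$ is at most $2$. For fractional drawings $\mu,\nu$ of two such matrices, let
$$\odd(\mu,\nu)=(\mu\times\nu)(\kappa=-1)=\frac12\Big(|\mu||\nu|-\iint\kappa\,d\mu\,d\nu\Big).$$
The event $\{a,b\}\cap\{u,v\}\ne\emptyset$ has measure at most $16/n$. In particular, $|\odd(\mu,\nu)-\odd(\nu,\mu)|\le16/n$.

Suppose that the degrees of $G$ are at most $2d$. Take the vectors $s_e$ of a drawing that attains $\ocr_-(G)$, and put mass $1/(nd)$ on $(a,b,s_{ab})$ for both orientations of every edge. This is a fractional drawing $\mu_G$ of $M_G/d$, and
\begin{equation}\label{eq:down}
\odd(\mu_G,\mu_G)\le\frac{8\,\ocr_-(G)}{n^2d^2}+\frac{16}n .
\end{equation}
Conversely, let $\nu$ be a fractional drawing of $M_F/n$ for a graph $F$. Independently for each edge $e$ of $F$, choose a random orientation $(a,b)$, and choose $s_e$ with probability proportional to $\nu(a,b,s_e)$. By Lemma \ref{lem:signs}, every outcome has at least $\ocr_-(F)$ independent pairs with $\kappa=-1$. Taking expectations gives
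\begin{equation}\label{eq:up}
\odd(\nu,\nu)\ge 8\,\ocr_-(F)/n^4 .
\end{equation}

For the rest of this section we let $n\to\infty$ and assume that $\log(1/\lambda)/\sqrt{\log n}\to\infty$. Put $\ell=\lceil\sqrt{\log n}\,\rceil$. We use the assumption in two ways: for all constants $c,C>0$,
\begin{equation}\label{eq:scales}
n\,(C\lambda^{c})^{\ell}\to0\qquad\text{and}\qquad\lambda\,C^{\ell}\to0 .
\end{equation}

\begin{theorem}\label{thm:transfer}
Let $F$ be a graph on $V$, and let $A$ be a symmetric nonnegative matrix with row sums at most $2$ and $\|A-M_F/n\|\le\lambda$. Then every fractional drawing $\mu$ of $A$ satisfies
$$\odd(\mu,\mu)\ge 8\,\ocr_-(F)/n^4-o(1).$$
\end{theorem}

Put $A'=M_F/n$ and $B=U+(A-A')/2$. Since $0\le A'\le U$ entrywise, we have $A\le2B$ and $A'\le2B$ entrywise. The row sums of $B$ are at most $2$, and $\|B-U\|\le\lambda$. Call a symmetric matrix $N$ \emph{dominated} if $|N_{uv}|\le B_{uv}$ for all $u,v$. Such a matrix has norm at most $2$. For any symmetric matrix $N$, let
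$$\val(N)=\max_{s\in\{\pm1\}^V}\ s^TNs/n .$$

Let $\mathcal C$ be the convex hull of the functions $(a,b)\mapsto\pm g(a)g(b)$, where $g\in\{\pm1\}^V$. A function on $V\times V$ has \emph{weight at most $R$} if it belongs to $R\,\mathcal C$. Weight is subadditive and submultiplicative, and the constant $1$ has weight $1$. If $\Psi$ has weight at most $R$, then
\begin{equation}\label{eq:mix}
\Big|\frac1n\sum_{a,b}(A-A')_{ab}\Psi(a,b)\Big|\le\lambda R .
\end{equation}
A \emph{test} is a family $W$ of functions $W_{uv}=W_{vu}\in\mathcal C$, for $u,v\in V$. For every $(a,b)$ it defines a dominated matrix $N^{ab}$ by $N^{ab}_{uv}=B_{uv}W_{uv}(a,b)$. The following lemma is the main step.

\begin{lemma}\label{lem:main}
Fix $\varepsilon\in(0,1)$. If $n$ is large enough, then for every test there is a function $\Psi$ of weight $e^{O(\ell)}$ such that $|\val(N^{ab})-\Psi(a,b)|\le5\varepsilon$ for all $a,b$. The implied constant depends only on $\varepsilon$.
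\end{lemma}

We will replace the sparse matrix $N^{ab}$ by a dense matrix with almost the same value, and estimate that value from a bounded number of entries. The first claim adapts an argument of Barak, Raghavendra and Steurer \cite{BRS11}.

\begin{claim}\label{cl:count}
If $N$ is dominated and $x\ge2\sqrt\lambda$, then at most $32/x^4$ eigenvalues of $N$ have absolute value at least $x$.
\end{claim}

\begin{proof}
Take $h\ge1$ orthonormal eigenvectors with eigenvalues at least $x$ as the columns of a matrix, and let $y_u\in\mathbb R^h$ be its rows. Then $\sum_u|y_u|^2=\sum_{u,v}\langle y_u,y_v\rangle^2=h$, and
$$xh\le\sum_{u,v}N_{uv}\langle y_u,y_v\rangle\le\sum_{u,v}B_{uv}|\langle y_u,y_v\rangle| .$$
Let $z_u=y_u\otimes y_u/|y_u|$, with $z_u=0$ if $y_u=0$. Then $|z_u|=|y_u|$ and $\langle y_u,y_v\rangle^2=|y_u||y_v|\langle z_u,z_v\rangle$. In particular $\langle z_u,z_v\rangle\le|\langle y_u,y_v\rangle|$. By the Cauchy--Schwarz inequality,
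$$x^2h^2\le\sum_{u,v}B_{uv}|y_u||y_v|\cdot\sum_{u,v}B_{uv}\langle z_u,z_v\rangle\le2h\Big(\frac1n\sum_{u,v}|\langle y_u,y_v\rangle|+\lambda h\Big)\le2h(\sqrt h+\lambda h).$$
As $2\lambda\le x^2/2$, this gives $h\le16/x^4$. The same applies to $-N$.
\end{proof}

For a matrix $T$ and $r\ge1$, put $|T|_r=(n^{-2}\sum_{u,v}|nT_{uv}|^r)^{1/r}$. Thus $|T|_2$ is the Frobenius norm, $|T|_1\le|T|_2$, and $|T|_r\le n|T|_2$.

\begin{claim}\label{cl:smooth}
If $N$ is dominated and $r\ge2$, then $|NTN|_r\le|T|_2+5\lambda^{2/r}|T|_r$ for every $T$.
\end{claim}

\begin{proof}
Let $T^+$ have entries $|T_{uv}|$. The entries of $NTN$ are bounded in absolute value by those of $BT^+B$, and $|UT^+U|_r=|T|_1$. The linear map $X\mapsto BXB-UXU$ has norm at most $3\lambda$ on $L^2(V\times V)$, and at most $5$ on $L^\infty(V\times V)$. By the Riesz--Thorin theorem, its norm on $L^r(V\times V)$ is at most $5\lambda^{2/r}$.
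\end{proof}

Put $K=\lceil8/\varepsilon^2\rceil$ and $\Lambda=48K^2$, and define the polynomials
$$\varphi(y)=\sum_{i\ge2\ell}\binom{2K\ell}{i}y^i(1-y)^{2K\ell-i},\qquad f(x)=x\,\varphi(x^2/4).$$

\begin{claim}\label{cl:poly}
Fix $r\ge2$. If $n$ is large enough, then

(i) $\|f(N)-N\|\le\varepsilon$ for every dominated $N$;

(ii) $|f(N)|_r\le\Lambda/2$ for every dominated $N$;

(iii) for every test and all $u,v$, the function $(a,b)\mapsto nf(N^{ab})_{uv}$ has weight $e^{O(\ell)}$.
\end{claim}

It will be important that $\Lambda$ does not depend on $r$.

\begin{proof}
(i) For $y\in[0,1]$, the number $\varphi(y)$ is the probability that a binomial variable with parameters $2K\ell$ and $y$ is at least $2\ell$. So $|f(x)-x|\le\varepsilon$ for $|x|\le\varepsilon$. If $\varepsilon\le|x|\le2$ and $y=x^2/4$, then the mean of this variable is at least $4\ell$. Chebyshev's inequality gives $1-\varphi(y)\le1/\ell$, so $|f(x)-x|\le2/\ell\le\varepsilon$.

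(ii) We have $\varphi(y)\le\binom{2K\ell}{2\ell}y^{2\ell}\le(eKy)^{2\ell}$ and $\varphi(y)\le1$. Hence
$$|f(x)|\le|x|\,(Kx^2)^i\qquad\text{for }|x|\le2\text{ and }0\le i\le2\ell .$$
For $0\le j\le\ell$ consider the polynomial $f_j(x)=f(x)/x^{2j}$, and let $T_j=f_j(N)$. Taking $i=j+1$ gives $|f_j(x)|\le K^{j+1}|x|^3$. Taking $i=j+\ell$ gives $|f_j(x)|\le K^j(4K\lambda)^\ell$ for $|x|<2\sqrt\lambda$.

By Claim \ref{cl:count}, the sixth powers of the eigenvalues of absolute value at least $2\sqrt\lambda$ add up to at most $\sum_{h\ge1}(32/h)^{3/2}<22^2$. Together with \eqref{eq:scales}, this shows that
$$|T_j|_2\le22K^{j+1}+K^j\sqrt n\,(4K\lambda)^\ell\le23K^{j+1}.$$
Now $T_{j-1}=NT_jN$. Put $\delta=5\lambda^{2/r}$ and apply Claim \ref{cl:smooth} $\ell$ times. Using \eqref{eq:scales} again, we get
$$|T_0|_r\le\sum_{j=1}^{\ell}\delta^{j-1}|T_j|_2+\delta^\ell n|T_\ell|_2\le\frac{23K^2}{1-\delta K}+23Kn(\delta K)^\ell\le24K^2 .$$

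(iii) Expanding a matrix power as a sum over walks shows that $(a,b)\mapsto((N^{ab})^i)_{uv}$ has weight at most $(B^i)_{uv}$. With $D=B-U$ we have
$$B^i=D^i+\sum_{j=0}^{i-1}D^jUB^{i-1-j}.$$
The absolute row sums of $D$ are at most $3$, so the entries of the $j$th summand are at most $3^j2^{i-1-j}/n$. Hence $n(B^i)_{uv}\le n\lambda^i+3^i\le2\cdot3^i$ for $i\ge\ell$. All exponents occurring in $f$ lie between $\ell$ and $4K\ell+1$, and the absolute values of its coefficients add up to at most $3^{2K\ell}$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
We use the fact that the maximum cut of a dense weighted graph can be estimated by sampling \cite{GGR98}. For $y=(y_{ij})_{1\le i<j\le k}$ let
$$\Phi(y)=\max_{s\in\{\pm1\}^k}\ \frac2{k^2}\sum_{i<j}y_{ij}s_is_j .$$
For a symmetric $n\times n$ matrix $Y$, let $Y[k]=(Y_{u_iu_j})_{i<j}$, where $u_1,\dots,u_k\in V$ are independent and uniform. There is a $k=k(\varepsilon,\Lambda)$ such that
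\begin{equation}\label{eq:sample}
|\val(Y/n)-\E\,\Phi(Y[k])|\le\varepsilon
\end{equation}
whenever $n\ge k$ and all entries of $Y$ lie in $[-\Lambda,\Lambda]$. Indeed, by the sampling lemma \cite[Lemma 10.16]{L12}, the expected cut distance between $Y$ and its sample tends to $0$ as $k\to\infty$, uniformly in $Y$. The maximum of the quadratic form of a kernel over all $[-1,1]$-valued functions is Lipschitz in the cut distance. Rounding to signs changes this maximum by $O(\Lambda/k)$.

Let $Y^{ab}=nf(N^{ab})$, and let $\tau$ truncate each coordinate to $[-\Lambda,\Lambda]$. We will choose a large constant $r$ at the end. By Claim \ref{cl:poly}(ii), a uniformly random entry $y$ of $Y^{ab}$ satisfies
\begin{equation}\label{eq:moment}
\E\,(|y|/\Lambda)^r\le2^{-r}.
\end{equation}
In particular $\E|y-\tau y|\le\Lambda2^{-r}$. With Claim \ref{cl:poly}(i) and \eqref{eq:sample}, we obtain
$$|\val(N^{ab})-\E\,\Phi(\tau Y^{ab}[k])|\le2\varepsilon+\Lambda2^{-r}.$$
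Choose a polynomial $P$ that differs from $\Phi$ by at most $\varepsilon$ on the cube $[-\Lambda,\Lambda]^{\binom k2}$. Since $\Phi\circ\tau$ is bounded, there is a $C'$, depending only on $\varepsilon$, such that
$$|\Phi(\tau y)-P(y)|\le\varepsilon+C'\sum_{i<j}(|y_{ij}|/\Lambda)^r\qquad\text{for all }y\text{ and all }r\ge\deg P .$$
Put $\Psi(a,b)=\E\,P(Y^{ab}[k])$. By \eqref{eq:moment},
$$|\val(N^{ab})-\Psi(a,b)|\le3\varepsilon+(\Lambda+C'k^2)2^{-r},$$
which is at most $5\varepsilon$ for a suitable $r=r(\varepsilon)$. The polynomial $P$ depends only on $\varepsilon$, so $\Psi$ has weight $e^{O(\ell)}$ by Claim \ref{cl:poly}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
For a fractional drawing $\nu$ of $A'$ and a test $W$, put
$$\Delta(\nu,W)=\int\frac{s^TN^{ab}s}{n}\,d(\mu-\nu)=\frac1n\sum_{u,v}B_{uv}\int W_{uv}(a,b)\,s(u)s(v)\,d(\mu-\nu),$$
where the variable of integration is $(a,b,s)$. Given $W$, let $\nu$ put all the mass of $(a,b)$ on a vector $s$ that attains $\val(N^{ab})$. By Lemma \ref{lem:main} and \eqref{eq:mix},
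$$\Delta(\nu,W)\le\frac1n\sum_{a,b}(A-A')_{ab}\val(N^{ab})\le15\varepsilon+\lambda e^{O(\ell)}.$$
Since $\varepsilon$ is arbitrary, \eqref{eq:scales} gives $\max_W\min_\nu\Delta(\nu,W)\le o(1)$.

Both $\nu$ and $W$ range over polytopes, and $\Delta$ is affine in each of them. By the minimax theorem, a single $\nu$ satisfies $\max_W\Delta(\nu,W)\le o(1)$. This says that
$$\frac1n\sum_{u,v}B_{uv}\,\gamma_{uv}=o(1),\qquad\text{where}\quad\gamma_{uv}=\max_{g\in\{\pm1\}^V}\Big|\int g(a)g(b)\,s(u)s(v)\,d(\mu-\nu)\Big| .$$
For a fixed second argument $(u,v,s')$, the function $\kappa$ equals $g(a)g(b)s(u)s(v)$, where $g(x)=\sigma(x,u)\sigma(x,v)s'(x)$. As $A,A'\le2B$, it follows that $\iint\kappa\,d(\mu-\nu)\,d\eta=o(1)$ for both $\eta=\mu$ and $\eta=\nu$. Also, $|\mu|$ and $|\nu|$ differ by at most $\lambda$. Therefore
$$\odd(\mu,\mu)=\odd(\nu,\mu)+o(1)=\odd(\mu,\nu)+o(1)=\odd(\nu,\nu)+o(1),$$
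and \eqref{eq:up} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:random}, \ref{thm:exp} and \ref{thm:sharp}(i)}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Put $d=np$, so that $d/\log n\to\infty$. With high probability all degrees of $F_p$ are at most $2d$, by the Chernoff bound, and $\|M_{F_p}-pM_F\|=O(\sqrt{d\log n})$, by the matrix Bernstein inequality \cite{Tr12}. So Theorem \ref{thm:transfer} applies to $A=M_{F_p}/d$ with $\lambda=d^{-1/3}$. Combining it with \eqref{eq:down}, we get
$$\ocr_-(F_p)\ge p^2\ocr_-(F)-o(p^2n^4).$$
For the reverse inequality, take a drawing of $F$ that attains $\ocr_-(F)$. The number of its independent odd pairs that survive in $F_p$ has mean $p^2\ocr_-(F)$ and variance $O(n^4p^2+n^6p^3)=o(n^8p^4)$. Now apply Chebyshev's inequality.

For $F=K_n$ we have $m=(1+o(1))pn^2/2$ with high probability. Theorem \ref{thm:hill} gives $\ocr_-(G(n,p))=(\frac1{16}+o(1))m^2$. The other eight crossing numbers lie between this value and \eqref{eq:upper}.
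\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
We have $\|M_{K_n}/n-U\|=1/n$. So Theorems \ref{thm:transfer} and \ref{thm:hill} imply that for every $\varepsilon>0$ there is a $C$ with the following property. If $n\ge C$ and $\|A-U\|\le e^{-C\sqrt{\log n}}$, then every fractional drawing $\mu$ of $A$ satisfies
\begin{equation}\label{eq:eighth}
\odd(\mu,\mu)\ge1/8-\varepsilon .
\end{equation}
Indeed, counterexamples for $C=1,2,\dots$ would form a sequence contradicting Theorem \ref{thm:transfer}. Apply \eqref{eq:eighth} to $\mu_G$ with $d=2m/n$. By \eqref{eq:down}, we get $2\,\ocr_-(G)/m^2+16/n\ge1/8-\varepsilon$. This is the required lower bound if $C\ge16/\varepsilon$. The upper bound is \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
Let $G$ be $d$-regular, put $A=M_G/d$, and let $s_e$ be the vectors defining $\mu_G$. Let $C_0$ be the constant in \eqref{eq:eighth} for $\varepsilon=1/16$, and put $t=\lceil C_0\sqrt{\log n}/\log(1/\lambda)\rceil$.

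Take a uniformly random walk $v_0,\dots,v_t$, and let $\mu$ be the distribution of the marked pair $(v_0,v_t,\prod_is_{v_{i-1}v_i})$, where the product is taken coordinatewise. This is a fractional drawing of $A^t$, and $\|A^t-U\|\le\lambda^t\le e^{-C_0\sqrt{\log n}}$.

The value of $\kappa$ for two walks is the product of its values for the $t^2$ pairs of their edges, since the factors at inner vertices cancel. Each edge of a random walk is uniformly distributed. So \eqref{eq:eighth} and \eqref{eq:down} give
$$\frac1{16}\le\odd(\mu,\mu)\le t^2\odd(\mu_G,\mu_G)\le t^2\Big(\frac{2\,\ocr_-(G)}{m^2}+\frac{16}n\Big).$$
Since $t^2=O(\log n)$, we conclude that $\ocr_-(G)\ge m^2/(64t^2)$ for large $n$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}(ii)}\label{sec:constr}

We start with a small expander and pass to an exponentially larger cover, in which the crossings of the small graph can be cancelled. A random choice keeps the cover an expander. This choice is modelled on the proof that good self-dual codes exist \cite{MST72}. Quotients of the cube by codes play a related role in the work of Khot and Naor \cite{KN06}, and eigenvalues of covers are computed through signed matrices as in \cite{BL06}.

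\textbf{The base graph.} For large $q$ there is a $32$-regular $\frac12$-expander $H$ on $\{1,\dots,q\}$ \cite{F08}. It has $2g$ edges, where $g=8q$. An Euler tour splits them into $g$ pairs of adjacent edges.

We define a symmetric matrix $X$ over $\FF_2$ with zero diagonal, indexed by $E(H)$. For independent edges $e,e'$, let $X_{ee'}$ be the parity of the number of pairs $(u,v)\in e\times e'$ with $u<v$. Regard the entries of the $g$ chosen pairs as variables, and set all remaining entries to $0$. The Pfaffian of $X$ is multilinear in the variables, and their product has coefficient $1$. So we can choose their values to make $X$ nonsingular.

A nonsingular alternating matrix can be written as $X=PJP^T$, where $P$ is invertible and $J=\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$. If $\alpha_1,\dots,\alpha_g,\beta_1,\dots,\beta_g$ are the columns of $P$, then
\begin{equation}\label{eq:sympl}
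X=\sum_{i=1}^g\big(\alpha_i\beta_i^T+\beta_i\alpha_i^T\big).
\end{equation}
Replace $P$ by $PS$, where $S$ is a uniformly random matrix with $SJS^T=J$. Equation \eqref{eq:sympl} still holds. The symplectic group is transitive on nonzero vectors. Hence for every nonzero $\xi\in\FF_2^g$, the vector $\alpha_\xi=\sum_i\xi_i\alpha_i$ is uniformly distributed over the nonzero vectors of $\FF_2^{E(H)}$.

\textbf{The cover.} Let $H'$ have vertex set $V(H)\times\FF_2^g$. For each edge $e=uv$ of $H$ and each $x\in\FF_2^g$, join $(u,x)$ to $(v,x+(\alpha_1(e),\dots,\alpha_g(e)))$. The graph $H'$ is $32$-regular.

\begin{claim}\label{cl:cover}
For some choice of $S$, the graph $H'$ is a $\lambda_0$-expander, where $\lambda_0=0.9998$.
\end{claim}

\begin{proof}
The characters of $\FF_2^g$ split $M_{H'}/32$ into blocks $A_\xi$, $\xi\in\FF_2^g$. Here $A_\xi$ is obtained from $A_0=M_H/32$ by giving each edge $e$ the sign $(-1)^{\alpha_\xi(e)}$. It suffices to show that $\|A_\xi\|\le\lambda_0$ for all $\xi\ne0$.

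Fix $\xi\ne0$ and $s\in\{\pm1\}^q$. Then $s^TA_\xi s/q$ is the average of $16q$ independent uniform signs, conditioned on avoiding one outcome. By Hoeffding's inequality, its absolute value exceeds $0.9$ with probability at most $4e^{-6.48q}$. There are fewer than $2^{9q}<e^{6.24q}$ choices of $(\xi,s)$. So for some $S$ we have $|s^TA_\xi s|\le0.9q$ for all of them.

Let $y$ be a unit eigenvector of $A_\xi$, $\xi\neq0$, with eigenvalue $\theta$. Write the vector $(|y_u|)_u$ as a constant vector plus a vector $z$ orthogonal to the constants. Comparison with $A_0$ gives $|\theta|\le1-|z|^2/2$. Taking $s$ to be the vector of signs of $y$ gives $|\theta|\le0.9+3|z|$. If $|z|\ge0.02$, the first bound is at most $\lambda_0$. Otherwise the second one is.
\end{proof}

\textbf{The graph $G$.} Put $t=\lceil\log\lambda/\log\lambda_0\rceil=O(\log(1/\lambda))$. The matrix $M=(M_{H'})^t$ has the required eigenvalues, but it describes a multigraph. We make it simple by blowing up the vertices.

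Let $j=5t+1$, and let $\mathbb L$ be the field with $2^{4j}$ elements. Let $S_1,S_2,\dots$ be the cosets of its multiplicative subgroup of index $2^j-1$. There are at least $32^t$ of them, and they have a common size $h\ge2^{3j}$. A nontrivial additive character has sum at most $2^{2j}$ in absolute value over each $S_i$. This follows from Parseval's identity, because each such sum is shared by $h$ characters.

Let $G$ have vertex set $V(H')\times\mathbb L$. Join $(z,y)$ to $(z',y')$ if $y+y'\in S_i$ for some $i\le M_{zz'}$. This is a simple regular graph of degree $d=32^th=e^{O(t)}$. As $t=O(q)$, we have $q\le\log n=O(q)$.

The characters of $\mathbb L$ split $M_G/d$ into blocks. The trivial character gives $M/32^t$. Every other block is bounded entrywise, in absolute value, by $2^{-j}M/32^t$. So all nontrivial eigenvalues of $M_G/d$ have absolute value at most $\max\{\lambda_0^t,2^{-j}\}\le\lambda$.

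\textbf{The drawing.} For each unordered pair $z,z'$ of vertices of $H'$, possibly equal, number the walks of length $t$ from one to the other by $1,\dots,M_{zz'}$. Assign the $i$th walk to the edges of $G$ defined by $z$, $z'$ and $S_i$. Projecting to $H$, every edge $e$ of $G$ gets a walk in $H$, which we call its \emph{trace}. Let $w_e\in\FF_2^{E(H)}$ be the sum of the edges of the trace.

The vertices of $G$ are triples $(u,x,y)\in V(H)\times\FF_2^g\times\mathbb L$. Order them by $u$, breaking ties arbitrarily, and put
$$s_e(u,x,y)=(-1)^{\sum_i(\beta_i\cdot w_e)\,x_i}.$$
Take the drawing given by Lemma \ref{lem:signs}.

\begin{claim}
If the traces of $e$ and $e'$ have no common vertex, then $e$ and $e'$ cross an even number of times.
\end{claim}

\begin{proof}
The edges are independent. The coordinates $x_i$ at the two ends of $e$ differ by $\alpha_i\cdot w_e$, and similarly for $e'$. By \eqref{eq:sympl}, the four factors of $\kappa$ that come from $s_e$ and $s_{e'}$ have product $(-1)^{w_e^TXw_{e'}}$.

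Every edge of one trace is independent of every edge of the other. Expand $w_e^TXw_{e'}$ by the definition of $X$. The contributions of the inner vertices of the traces cancel. What remains is the parity of the number of pairs $u<v$, where $u$ is one of the two ends of the first trace and $v$ is one of the two ends of the second. Thus the four factors $\sigma$ also have product $(-1)^{w_e^TXw_{e'}}$, and $\kappa=1$.
\end{proof}

The trace of a uniformly random edge of $G$ has the same vertex set, in distribution, as a uniformly random walk of length $t$ in $H$. Two independent such walks meet with probability at most $(t+1)^2/q$. Consequently
$$\ocr(G)\le\frac{(t+1)^2}{2q}\,m^2=O\Big(\frac{\log^2(1/\lambda)}{\log n}\Big)m^2 .$$
This completes the proof of Theorem \ref{thm:sharp}. \qed

\section{Proof of Theorem \ref{thm:acr}}\label{sec:acr}

The second statement follows from the first and Theorem \ref{thm:sharp}(ii). Suppose that the first statement fails. Then there is a sequence of regular $\frac12$-expanders with $n\to\infty$ and $\acr(G)=o(m^2)$.

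Orient the edges. Let $\partial:\mathbb R^E\to\mathbb R^V$ be the boundary map, and call the elements of its kernel \emph{cycles}. Take a drawing that attains $\acr(G)$. We use its intersection pairing, a bilinear form $Q$ on $\mathbb R^E$ \cite[Section 3]{SS26}. It is given by $Q(e,e)=1$ and by $Q(e,f)=I(e,f)$ for independent edges. For distinct edges directed away from a common vertex, $Q(e,f)$ is $I(e,f)+1$ if $e$ precedes $f$ in the rotation at that vertex, read from a fixed starting point, and $I(e,f)$ otherwise.

Two closed curves in the plane have signed intersection number zero, so $Q$ vanishes on every pair of cycles \cite{SS26}. Directly from the definition,
\begin{equation}\label{eq:pairing}
Q(z,z')+Q(z',z)=\langle\partial z,\partial z'\rangle\quad\text{for all }z,z'\in\mathbb R^E,\qquad\sum_{e,f}|Q(e,f)|=o(m^2).
\end{equation}

Let $\Pi$ be the orthogonal projection of $\mathbb R^E$ onto the image of $\partial^T$, the orthogonal complement of the cycles. Fix a vertex $v_0$. For each $x\in V$ let $p_x\in\mathbb Z^E$ be a path from $v_0$ to $x$, and put $i_x=\Pi p_x$. Then $p_x-i_x$ is a cycle, and $\Pi e=i_b-i_a$ for an edge $e$ from $a$ to $b$.

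From now on, $e,f$ are uniformly random oriented edges and $x,y,z,x',y'$ are uniformly random vertices, all independent. We write $\xi\approx0$ if $\xi$ tends to $0$ in probability.

By the spectral gap, every function $\phi:V\to\mathbb C$ satisfies
\begin{equation}\label{eq:poincare}
\E|\phi(x)-\phi(x')|^2\le2\,\E|\phi(b)-\phi(a)|^2,\qquad\text{where }e=ab.
\end{equation}
Let $\phi$ be a real function that may depend on random variables other than $e,x,x'$. Applying \eqref{eq:poincare} to $\exp(\sqrt{-1}\,t\phi)$, with $t$ a standard Gaussian, shows that
\begin{equation}\label{eq:spread}
\phi(b)-\phi(a)\approx0\quad\text{implies}\quad\phi(x)-\phi(x')\approx0 .
\end{equation}
Taking $t=2\pi$ gives the same implication modulo $1$.

\begin{claim}\label{cl:potential}
$Q(e,i_y-i_{y'})\approx0$ and $Q(\Pi e,f)\approx0$.
\end{claim}

\begin{proof}
For $h\in\mathbb R^E$, let $\phi(v)$ be $\langle h,i_v\rangle$ minus a median of these numbers, so that $\partial^T\phi=\Pi h$. Let $\bar\phi$ be the truncation of $\phi$ to $[-1,1]$. Then
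$$|\partial^T\bar\phi|^2\le\langle\partial^T\phi,\partial^T\bar\phi\rangle=\langle h,\partial^T\bar\phi\rangle\le2\|h\|_1 .$$
Since $0$ is a median of $\bar\phi$, inequality \eqref{eq:poincare} gives $\E\,\bar\phi(x)^2\le2\,\E(\bar\phi(x)-\bar\phi(x'))^2\le8\|h\|_1/m$. If $h$ is a random row or column of $Q$, then this bound has expectation $o(1)$ by \eqref{eq:pairing}. For the row $Q(e,\cdot)$ we get $\phi(y)\approx0$ and $\phi(y')\approx0$, which gives the first statement. For the column $Q(\cdot,f)$ we get $\phi\approx0$ at both ends of $e$, which gives the second.
\end{proof}

Define $\rho(u,v)=Q(i_u,i_v)$ and $\psi(u,v)=Q(p_u,i_v)$. For a function $R$ on $V\times V$, put
$$\square R=R(x,y)-R(x,y')-R(x',y)+R(x',y').$$

\begin{claim}\label{cl:rect}
$\square\rho\approx0$, and $\square\psi\approx0$ modulo $1$.
\end{claim}

\begin{proof}
By \eqref{eq:pairing} and Claim \ref{cl:potential}, we have $Q(e-\Pi e,f)\approx0$. Since $e-\Pi e$ is a cycle, we may replace $f$ by $\Pi f$ here. Now \eqref{eq:spread}, applied to the edge $f$, gives $Q(e-\Pi e,i_y-i_{y'})\approx0$. By Claim \ref{cl:potential} it follows that $Q(\Pi e,i_y-i_{y'})\approx0$. Applying \eqref{eq:spread} to the edge $e$ gives $\square\rho\approx0$.

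For $e=ab$, the vector $w=p_b-p_a-e$ is an integer cycle. So $Q(w,i_v)=Q(w,p_v)$ is an integer for every $v$. Hence $Q(p_b-p_a,i_y-i_{y'})$ is congruent modulo $1$ to $Q(e,i_y-i_{y'})$. The second statement now follows from Claim \ref{cl:potential} and \eqref{eq:spread} modulo $1$.
\end{proof}

Let
$$\hex R=R(x,y)+R(y,z)+R(z,x)-R(y,x)-R(z,y)-R(x,z).$$
This expression does not change if each term $R(u,v)$ is replaced by $R(u,v)-R(u,y')-R(x',v)+R(x',y')$. By Claim \ref{cl:rect}, we have $\hex\rho\approx0$, and $\hex\psi\approx0$ modulo $1$.

Consider $Z=\rho(x,y)+\rho(y,z)+\rho(z,x)$. If $u,v,v_0$ are distinct, then $\rho(u,v)+\rho(v,u)=1$ by \eqref{eq:pairing}. So $\hex\rho=2Z-3$ with high probability, and $Z-\frac32\approx0$.

On the other hand, expanding $Q(p_u-i_u,p_v-i_v)=0$ and using \eqref{eq:pairing} gives
$$\rho(u,v)\equiv Q(p_u,i_v)+Q(i_u,p_v)\equiv\psi(u,v)-\psi(v,u)\pmod 1 .$$
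So $Z\equiv\hex\psi\approx0$ modulo $1$, a contradiction. \qed

\bigskip

\noindent\textbf{Remarks.}

1. We do not know whether the condition on $p$ in Theorem \ref{thm:random} is needed. For random regular graphs of large constant degree, Theorem \ref{thm:sharp}(i) gives $\ocr_-=\Omega(m^2/\log n)$. By Theorem \ref{thm:sharp}(ii), a constant bound on $\lambda$ cannot give more, so an improvement has to use some other property of random graphs.

\begin{problem}
Is $\ocr(G(n,p))=(\frac1{16}+o(1))m^2$ with high probability whenever $np\to\infty$?
\end{problem}

2. The graphs of Section \ref{sec:constr} are far from extremal for the Crossing Lemma. They do not decide the question of Alm\'asi and T\'oth \cite{AT26a} whether $k$-odd-planar graphs can have more edges than $k$-planar graphs.

3. By Theorem \ref{thm:acr} and \eqref{eq:upper}, the parameters $\acr$ and $\cro$ have the same order on regular $\frac12$-expanders.

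\begin{problem}
Is $\cro(G)=O(\acr(G))$ for all graphs?
\end{problem}

\end{document}
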